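\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\pt{\partial}
\def\cC{\mathcal C}
\def\cJ{\mathcal J}
\def\cL{\mathcal L}
\def\cV{\mathcal V}
\def\cX{\mathcal X}
\def\cY{\mathcal Y}
\def\ve{\varepsilon}
\def\bphi{\bar\varphi}
\DeclareMathOperator\GG{G}
\DeclareMathOperator\RE{Re}
\DeclareMathOperator\inj{inj}

\begin{document}
\title[Singularities with bounded torsion]{Laplacian flow for closed $\GG_2$ structures: finite-time singularities with bounded torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53E99, 53C25, 53C10}
\keywords{Laplacian flow, $\GG_2$ structure, torsion, finite-time singularity, Calabi--Yau cone}

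\begin{abstract}
We determine how far the velocity and the torsion control the Laplacian flow for closed $\GG_2$ structures on compact manifolds.
(1).~The flow extends past a finite time $T_0$ if its velocity is at most $c/(T_0-t)$, where $c>0$ is universal.
(2).~There are solutions which become singular at a finite time $T_0$ although their torsion stays bounded. This answers a question of Lotay and Wei in the negative.
(3).~These solutions have velocity at most $C/(T_0-t)$, so the rate in (1) is optimal. Their curvature blows up at arbitrarily high polynomial rates.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This article concerns the question of which quantities must blow up when the Laplacian flow on a compact $7$-manifold becomes singular. We show that the velocity must blow up at least at the scale-invariant rate, that this rate is attained, and that the torsion need not blow up at all.

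\subsection{Background}
Bryant \cite{Br} proposed to search for torsion-free $\GG_2$ structures by means of the flow
\begin{equation}\label{flow}
\frac{\pt}{\pt t}\varphi=\Delta_\varphi\varphi,\qquad d\varphi=0.
\end{equation}
On a compact manifold $M^7$ each closed $\GG_2$ structure generates a unique solution on a maximal interval $[0,T_0)$ \cite{BX}. Let $T$ be the torsion and $Rm$ the curvature of the associated metric $g(t)$, and put
\[
\Lambda(t)=\sup_M\big(|\nabla T|^2+|Rm|^2\big)^{\frac12},\qquad v(t)=\sup_M|\Delta_\varphi\varphi|.
\]
Lotay and Wei \cite[Theorems 1.3 and 1.6]{LW} proved that if $T_0<\infty$, then $\Lambda(t)\ge c/(T_0-t)$ and the velocity $v$ is unbounded. They asked whether the torsion must be unbounded as well \cite[\S1.4 and \S10]{LW}. The scalar curvature of $g$ is $-|T|^2$, so this is the counterpart of the scalar curvature extension problem for Ricci flow.

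Fine and Yao \cite{FY} gave a positive answer for the hypersymplectic flow, a reduction of \eqref{flow} to four dimensions. In general, Chen \cite{Chen} showed that bounded torsion implies noncollapsing, and that blow-up limits are then torsion-free with maximal volume growth. More recently, He and Yan \cite{HY1,HY2} established forward and backward pseudolocality under a torsion bound, and Li, Li and Zheng \cite{LLZ} proved extension under a torsion bound together with an integral bound on part of the Weyl tensor. Finite-time singularities arise from noncompact shrinking solitons \cite{La,HN}, but we know of no earlier example on a compact manifold.

\subsection{Long time existence}
Chen \cite[Theorems 5.2 and 5.3]{Chen} showed that at a finite singular time $\int_0^{T_0}v\,dt=\infty$, and that $\limsup_{t\to T_0}(T_0-t)v(t)>0$ provided $\int_0^{T_0}(T_0-t)\sup_M|T|^4dt<\infty$. In \S\ref{sec:long} we remove the last assumption and make the lower bound universal.

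\begin{thm}\label{thmA}
There is a universal constant $C_0$ such that every solution of \eqref{flow} on a compact $7$-manifold satisfies
\begin{equation}\label{expbound}
\Lambda(t)\le\max\{\Lambda(0),\inj(g(0))^{-2}\}\exp\Big(C_0+C_0\int_0^tv(s)\,ds\Big).
\end{equation}
In particular, if the maximal time $T_0$ is finite, then
\[
\limsup_{t\nearrow T_0}\,(T_0-t)\,v(t)\ge C_0^{-1}.
\]
\end{thm}

\noindent The proof is short. It combines the blow-up argument of \cite[\S8]{LW} with an iteration in the manner of Wang \cite{Wa}. See \cite{KMW} for a universal gap of this kind in Ricci flow, and \cite{YL} for local curvature estimates along \eqref{flow}.

\subsection{Singularities with bounded torsion}
Our main result is the following.

\begin{thm}\label{thmB}
There are a compact $6$-manifold $N$ and a non-flat asymptotically conical Calabi--Yau $3$-fold $X$ with the following property. For every integer $n\ge1$ there are a solution $\varphi(t)$ of \eqref{flow} on $M=S^1\times N$, with finite maximal time $T_0$, and a constant $C$, such that for all $t\in[0,T_0)$:
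\begin{enumerate}
\item[(a)] $C^{-1}(T_0-t)^{-\frac{5n}3}\le\sup_M|Rm|\le C(T_0-t)^{-\frac{5n}3}$;
\item[(b)] $\sup_M|T|\le C\big(1+(T_0-t)^{\frac{5n}6-1}\big)$;
\item[(c)] $\sup_M|\Delta_\varphi\varphi|\le C(T_0-t)^{-1}$.
\end{enumerate}
For suitable base points, $(M,(T_0-t)^{-\frac{5n}2}\varphi(t))$ converges smoothly, as $t\nearrow T_0$, to $\R\times X$ with its product torsion-free $\GG_2$ structure.

In particular, for $n\ge2$ the torsion and the scalar curvature are uniformly bounded on $M\times[0,T_0)$, but the flow does not extend past $T_0$.
\end{thm}

\noindent Parts (a) and (c) also show that Theorem \ref{thmA} is sharp up to the value of $C_0$, even among flows with bounded torsion. A bound $v\le C/(T_0-t)$ with large $C$ does not imply extension, and the exponential in \eqref{expbound} cannot be replaced by a function of subexponential growth.

The general mechanism, in which a decaying solution of the linearized flow on a stationary cone drives the shrinking of a smooth model asymptotic to that cone, is due to Vel\'azquez \cite{Ve} for mean curvature flow. Stolarski \cite{St1} showed that the mean curvature can remain bounded in such examples, and carried the mechanism over to Ricci flow \cite{St2}; see also \cite{SS} for Lagrangian mean curvature flow. For Ricci flow, recent preprints show that bounded scalar curvature implies extension in dimension four \cite{OA2}, but not in sufficiently high dimensions \cite{OA1}. We use none of these results.

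\subsection{The construction}
The Laplacian flow preserves the cohomology class of $\varphi$, so a shrinking model must have an \emph{exact} $3$-form. It must also approach its cone slowly. In \S\ref{sec:model} we find such a model among the smoothings of the $A_2$ singularity
\[
z_1^2+z_2^2+z_3^2+w^3=0,
\]
using the cone metric of Li and Sun \cite{LS} and the existence theory of Conlon and Hein \cite{CH}. The manifold $N$ is obtained from a quintic with one such singular point by inserting $X$.

We work with $2$-form potentials, for which the linearized flow, modulo gauge, is the heat equation. In \S\ref{sec:liouville} we find a gap in the growth rates of harmonic $2$-forms on the cone and deduce Liouville theorems. In \S\ref{sec:approx} we write down an approximate solution in which $X$ has size $(T_0-t)^{5n/6}$. In \S\ref{sec:linear} we invert the linearized operator, using the initial data to remove finitely many unstable modes. The use of Liouville theorems to prove weighted estimates is a familiar device in gluing problems; see \cite{BK} for Ricci flow. We complete the proof of Theorem \ref{thmB} in \S\ref{sec:sing}, and list some open questions in \S\ref{sec:remarks}.

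\section{Closed $\GG_2$ structures}\label{sec:prelim}

We use the conventions of \cite{LW}, except that $\Delta=dd^*+d^*d$ always denotes the nonnegative Hodge Laplacian. For a closed $\GG_2$ structure $\varphi$ with $\psi=*\varphi$, we write
\[
\tau(\varphi)=d^*\varphi=-*d\psi=-2T,\qquad\text{so that}\qquad\Delta_\varphi\varphi=d\tau(\varphi).
\]
Along \eqref{flow} we have, for a universal $C$ (see \cite[\S3.1 and \S8]{LW}),
\begin{equation}\label{vel}
|\pt_tg|+|T|^2\le C|\Delta_\varphi\varphi|.
\end{equation}

The next lemma is a form of the linearization of Bryant and Xu \cite{BX}.

\begin{lem}\label{lem:lin}
Let $\varphi$ be a closed $\GG_2$ structure and $\chi$ a closed $3$-form of small pointwise norm. Then
\begin{equation}\label{lin}
\tau(\varphi+\chi)=\tau(\varphi)-d^*\chi-\cV(\chi)\lrcorner\varphi+d\mathcal A(\chi)+\mathcal Q(\chi).
\end{equation}
Here $\mathcal A(\chi)$ is a $1$-form depending linearly and algebraically on $\chi$, and $\cV(\chi)$ is a vector field of the form $\varphi*\nabla\chi+T*\chi$. The remainder is
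\[
\mathcal Q(\chi)=q_1(\chi)*T+q_2(\chi)*\nabla\chi,
\]
where $q_1,q_2$ are universal smooth $\GG_2$-equivariant maps vanishing at $0$.
\end{lem}

\begin{proof}
The derivative of $\varphi\mapsto\psi$ is $*(\frac43\pi_1+\pi_7-\pi_{27})$; see \cite[\S10.3]{Jo}. Hence, up to terms of the form $\mathcal Q$,
\[
\tau(\varphi+\chi)-\tau(\varphi)=-d^*\chi+\tfrac73d^*\pi_1\chi+2d^*\pi_7\chi.
\]
Write $\pi_1\chi=f\varphi$ and $\pi_7\chi=*(\alpha\wedge\varphi)$. As $d\varphi=0$, we have
\[
d^*(f\varphi)=f\tau(\varphi)-*(df\wedge\psi),\qquad d^*{*}(\alpha\wedge\varphi)=-*(d\alpha\wedge\varphi)=d\alpha-3\pi_7d\alpha.
\]
Put $\mathcal A(\chi)=2\alpha$, define $\cV(\chi)$ by $\cV(\chi)\lrcorner\varphi=\frac73*(df\wedge\psi)+6\pi_7d\alpha\in\Omega^2_7$, and absorb $\frac73f\tau(\varphi)$ in $\mathcal Q$.
\end{proof}

Suppose that $\varphi$ is torsion-free, and let $\tau'$ be the linearization of $\tau$ at $\varphi$. Then \eqref{lin} gives, for every $2$-form $\eta$,
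\begin{equation}\label{lin0}
\tau'(d\eta)=-\Delta\eta-\cV(d\eta)\lrcorner\varphi+d\big(\mathcal A(d\eta)+d^*\eta\big).
\end{equation}
In this case $\Delta$ commutes with $V\mapsto V\lrcorner\varphi$, vector fields being identified with $1$-forms. Diffeomorphism invariance gives $\tau'(d(V\lrcorner\varphi))=0$.

\section{Long time existence}\label{sec:long}

Let $\mathsf r(t)=\min\{\inj(g(t)),\Lambda(t)^{-1/2}\}$. Note that $\int v\,dt$ is invariant under parabolic rescaling.

\begin{lem}\label{lem:step}
There are universal constants $\epsilon_0>0$ and $C>1$ such that, for a compact solution of \eqref{flow}, $\int_a^bv\,dt\le\epsilon_0$ implies $\mathsf r(b)\ge\mathsf r(a)/C$.
\end{lem}

\begin{proof}
Normalize $\mathsf r(a)=1$. We claim that $\Lambda$ is bounded on $[a,b]$ by a universal constant if $\epsilon_0$ is small. If not, there are flows with $\mathsf r_i(a_i)=1$ and $\int_{a_i}^{b_i}v_i\,dt\to0$, such that $Q_i=\max_{[a_i,b_i]}\Lambda_i\to\infty$. Let the maximum be attained at $(x_i,t_i)$. By the doubling-time estimate \cite[Proposition 4.1 and Corollary 5.4]{LW}, we have $t_i-a_i\ge c$, and the flow continues past $t_i$ for time $c/Q_i$ with $\Lambda_i\le2Q_i$. Rescale parabolically by $Q_i$ about $(x_i,t_i)$.

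The metrics $Q_ig_i(a_i)$ have curvature tending to $0$ and injectivity radius tending to $\infty$. By \eqref{vel} they are $(1+o(1))$-bi-Lipschitz to $Q_ig_i(t_i)$. So the volume of the $Q_ig_i(t_i)$-ball about $x_i$ of any fixed radius tends to the Euclidean value, and \cite{CGT} bounds the injectivity radius at $x_i$ from below. The compactness theorem \cite[Theorem 1.5]{LW} now gives a complete limit flow with $|\nabla T|^2+|Rm|^2=1$ at the base point at time $0$.

The limit has zero velocity for $t\le0$. By \eqref{vel} it is torsion-free, hence Ricci-flat. Its balls about the base point have Euclidean volume, so it is flat by the Bishop--Gromov theorem. This contradiction proves the claim.

Finally, by \eqref{vel} the unit balls of $g(b)$ have a universal lower volume bound. So \cite{CGT} gives a universal lower bound for $\inj(g(b))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
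Divide $[0,t]$ into at most $1+\epsilon_0^{-1}\int_0^tv$ intervals to which Lemma \ref{lem:step} applies. Since $\Lambda\le\mathsf r^{-2}$, this proves \eqref{expbound}. If $T_0<\infty$, then $\Lambda(t)\ge c/(T_0-t)$ by \cite[Theorem 1.3]{LW}. Hence $C_0\int_0^tv\ge\log\frac1{T_0-t}-C$, which gives the last assertion.
\end{proof}

\section{The singularity model}\label{sec:model}

From now on we work on products of a $6$-manifold with $\R$, on which the coordinate is $\theta$. \emph{All forms, vector fields and metrics are assumed invariant under translation in $\theta$}, unless stated otherwise, and integrals are taken over the $6$-manifold. We pass to the quotient $S^1=\R/\mathbb Z$ at the end.

If $\omega$ is a K\"ahler form and $\Omega$ a nowhere vanishing holomorphic $3$-form on a complex $3$-fold, then $d\theta\wedge\omega+\RE\Omega$ is a closed $\GG_2$ structure. It is torsion-free, with the product metric, when
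\begin{equation}\label{MA}
\tfrac16\omega^3=\tfrac i8\Omega\wedge\bar\Omega.
\end{equation}

\subsection{The cone}
Let $f_0=z_1^2+z_2^2+z_3^2+w^3$ and $\cC=\{f_0=0\}\setminus\{0\}\subset\C^4$. Li and Sun \cite[Corollary 1.6]{LS} proved that $\cC$ has a Ricci-flat K\"ahler cone metric $dr^2+r^2g_L$, with K\"ahler form $\omega_\cC=\frac i2\pt\bar\pt r^2$, whose Reeb field is the natural one. This means that $Z=r\pt_r$ generates the dilations
\[
(z,w)\mapsto(\kappa^{9/5}z,\kappa^{6/5}w),\qquad\kappa>0.
\]
The exponents are fixed by the requirement that the holomorphic volume form scale by $\kappa^3$. In particular, the flow of $JZ$ is periodic with period $10\pi/3$. The link $L$ is a Brieskorn homotopy $5$-sphere \cite[\S\S8--9]{Mi}; we need only $b_1(L)=b_2(L)=0$.

Let $\Omega_\cC$ be $i$ times the Poincar\'e residue of $dz_1dz_2dz_3dw/f_0$. Scale $r$ so that \eqref{MA} holds, and put $\varphi_\cC=d\theta\wedge\omega_\cC+\RE\Omega_\cC$.

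A tensor $\alpha$ on $\R\times\cC$ is \emph{homogeneous of rate $\mu$} if $\nabla_Z\alpha=\mu\alpha$. In this section and the next, $\alpha=O(r^\mu)$ means $|\nabla^j\alpha|\le C_jr^{\mu-j}$ for all $j$. Identifying forms along rays by parallel transport, we have
\begin{equation}\label{conelap}
\Delta=-\nabla_r\nabla_r-5r^{-1}\nabla_r+r^{-2}\cL,
\end{equation}
where $\cL$ is a self-adjoint elliptic operator on $L$.

\begin{lem}\label{lem:oneforms}
Suppose $-4<\RE\mu<0$. On functions, and on $1$-forms, $\Delta$ maps the homogeneous sections of rate $\mu$ bijectively to those of rate $\mu-2$.
\end{lem}

\begin{proof}
The map is $\cL+4-(\mu+2)^2$. As the cone is Ricci-flat, $\Delta=\nabla^*\nabla$ in these degrees, so $\cL\ge0$. By hypothesis $(\mu+2)^2\notin[4,\infty)$.
\end{proof}

We shall also use radial integration. Write a closed $3$-form as $d\theta\wedge\alpha+\gamma$, with $\alpha$ and $\gamma$ closed forms on $\cC$. If it is homogeneous of rate $\mu\ne-2,-3$, then
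\[
-(\mu+2)^{-1}d\theta\wedge(Z\lrcorner\alpha)+(\mu+3)^{-1}Z\lrcorner\gamma
\]
is a homogeneous primitive of rate $\mu+1$. If instead it is $O(r^\mu)$ at infinity with $\mu<-3$, then integrating Cartan's formula along the flow of $Z$ from infinity gives a primitive which is $O(r^{\mu+1})$. Let $\sigma_\cC$ be the homogeneous primitive of $\varphi_\cC$ given by the formula above.

\subsection{A smoothing with vanishing real periods}
Let
\[
X_{a,b}=\{f_0+aw+b=0\}\subset\C^4,
\]
with $\Omega$ equal to $i$ times the Poincar\'e residue. The condition in the next lemma is the classical Boutroux condition on a cubic polynomial.

\begin{lem}\label{lem:periods}
There are $a,b$ such that $X=X_{a,b}$ is smooth and $\RE\Omega$ is exact.
\end{lem}

\begin{proof}
After translating $w$, we may consider $\{z_1^2+z_2^2+z_3^2+p(w)=0\}$ with $p=(w^2+1)(w-c)$ and $c\in\R$. This is smooth, and projection to $w$ is a Lefschetz fibration with critical values $c,\pm i$. Over each of the segments from $c$ to $\pm i$, the vanishing spheres $\sqrt{-p(w)}\,S^2$ sweep out a $3$-sphere. The total space is homotopy equivalent to the wedge of these two spheres. The integral of the residue form over either of them is $\pm2\pi\int\sqrt{-p(w)}\,dw$, taken along the segment.

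Substituting $w=c+s(i-c)$, we find that the two periods are $\pm2\pi P(c)$ and $\pm2\pi\overline{P(c)}$, where
\[
P(c)=(i-c)^2\int_0^1\sqrt{s(1-s)}\,\sqrt{(1-s)c+(1+s)i}\;ds.
\]
We take the principal square root, so the integral has argument in $(0,\pi/2)$. As $c$ runs through $\R$, the argument of $(i-c)^2$ runs from $0$ to $2\pi$. Hence $P(c)$ is real for some $c$. For this value all periods of $\Omega$ are imaginary.
\end{proof}

We fix this $X$. Since $X\simeq S^3\vee S^3$, we have $b_1(X)=b_2(X)=0$, and $X$ admits no complete flat metric.

\subsection{The Calabi--Yau metric}
We use the following result of Conlon and Hein \cite[Theorem 2.1(ii)]{CH}. On an asymptotically conical K\"ahler $3$-fold with K\"ahler form $\omega'$, if $f=O(r^\mu)$ with $-6<\mu<-2$, then $(\omega'+i\pt\bar\pt u)^3=e^f\omega'^3$ has a smooth solution $u=O(r^{\mu+2})$.

\begin{prop}\label{prop:model}
There is a torsion-free $\GG_2$ structure $\varphi_X=d\theta\wedge\omega+\RE\Omega$ on $\R\times X$ of the form $\varphi_X=d\sigma_X$, and an identification of the ends of $X$ and $\cC$, such that
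\begin{equation}\label{expansion}
\sigma_X=\sigma_\cC+\eta_2+\eta_3+O(r^{-19/5}).
\end{equation}
Here $\eta_p$ is homogeneous of rate $\mu_p=1-\frac{6p}5$, and $\tau'(d\eta_p)=0$, where $\tau'$ is the linearization of $\tau$ at $\varphi_\cC$.
\end{prop}

\begin{proof}
Say that a tensor $\alpha$ on the end \emph{has an expansion} if
\[
\alpha=\alpha_0+\alpha_2+\alpha_3+O(r^{-24/5}),
\]
with $\alpha_p$ homogeneous of rate $-6p/5$. This property is preserved by products and by smooth functions, because $2\cdot\frac{12}5=\frac{24}5$.

Choose a dilation-invariant complex line bundle along $\cC$ which is transverse to $\cC$ in $\C^4$. Over $\{1\le r\le2\}$, and for small $(a',b')$, the variety $X_{a',b'}$ is the graph of a unique small section, which depends smoothly on $(a',b')$. Dilation by $\kappa^{-1}$ takes $X$ to $X_{a',b'}$ with $(a',b')=(\kappa^{-12/5}a,\kappa^{-18/5}b)$. So these graphs identify the end of $\cC$ with the end of $X$. Taylor's theorem in $(a',b')$ shows that $\Omega$ and the complex structure of $X$ have expansions, whose leading terms are those of the cone.

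On the end put $h=r^2+u_2+u_3$, where $u_p$ is a real homogeneous function of rate $2-6p/5$. Let $\omega'=\frac i2\pt\bar\pt h$, computed on $X$. Then $\omega'$ has an expansion with leading term $\omega_\cC$, and
\[
\log\frac{\frac16\omega'^3}{\frac i8\Omega\wedge\bar\Omega}=\sum_{p=2,3}\big(f_p-\tfrac14\Delta u_p\big)+O(r^{-24/5}).
\]
Here $f_p$ is homogeneous of rate $-6p/5$ and independent of $u_2,u_3$. By Lemma \ref{lem:oneforms} we may choose the $u_p$ so that the sum vanishes.

Compose $h$ with a convex nondecreasing function which is constant on $(-\infty,s_0]$ and the identity on $[s_0+2,\infty)$, with $s_0$ large. This gives a plurisubharmonic function on $X$. Add a small multiple of $|z|^2+|w|^2$, cut off outside a large compact set. The result is strictly plurisubharmonic, so $\omega'$, restricted to large $r$, extends to an exact K\"ahler form on $X$. By the theorem of Conlon and Hein, there is an exact K\"ahler form $\omega=\omega'+O(r^{-24/5})$ satisfying \eqref{MA}.

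Thus $\varphi_X=\varphi_\cC+\chi_2+\chi_3+O(r^{-24/5})$. Comparing orders in $d\varphi_X=0$ and $\tau(\varphi_X)=0$ gives $d\chi_p=0$ and $\tau'(\chi_p)=0$. Radial integration yields a primitive of the form \eqref{expansion} on the end. By Lemma \ref{lem:periods}, $\varphi_X$ also has a global primitive. The difference of the two is exact on the end, as $b_1(L)=b_2(L)=0$. Subtracting the differential of a cut-off $1$-form from the global primitive gives $\sigma_X$.
\end{proof}

It is convenient to extend the cone coordinates inwards. Multiply $r\pt_r$ by a cut-off which vanishes for $r\le r_*$, is positive for $r>r_*$ and equals $1$ for large $r$, where $r_*$ is large. Call the resulting smooth vector field on $X$ again $Z$. Redefine $r$ on the set $\{Z\ne0\}$ by solving $Zr=r$, keeping it unchanged near infinity. This identifies the \emph{whole} of $\cC$ with an open subset of $X$, on which $Z=r\pt_r$. We set $r=0$ on its compact complement. The expansion \eqref{expansion} then holds on $\{r\ge1\}$.

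Let $D_\lambda$ be the flow of the (non-invariant) vector field $\mathcal E=\theta\pt_\theta+Z$ at time $-\log\lambda$, so that $r\circ D_\lambda=r/\lambda$. Pull-back by $D_\lambda$ preserves invariance. Define
\[
\sigma_\lambda=\lambda^3D_\lambda^*\sigma_X,\qquad\varphi_\lambda=d\sigma_\lambda.
\]
Then $\varphi_\lambda$ is torsion-free, with metric $\lambda^2D_\lambda^*g_X$. On $\{r\ge\lambda\}$ we have
\begin{equation}\label{scaledexp}
\sigma_\lambda=\sigma_\cC+\lambda^{12/5}\eta_2+\lambda^{18/5}\eta_3+O(\lambda^{24/5}r^{-19/5}),
\end{equation}
and on $\{r\le2\lambda\}$ we have $|\nabla^j\sigma_\lambda|\le C_j\lambda^{1-j}$. The bounds on the remainder in \eqref{scaledexp} and on $\sigma_\lambda$ persist under powers of $\lambda\pt_\lambda$. Indeed, applying $\lambda\pt_\lambda$ amounts to replacing $\sigma_X$ by $3\sigma_X-\mathrm{Lie}_{\mathcal E}\sigma_X$.

\subsection{The compact manifold}
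Let $Y\subset\C P^4$ be the quintic with affine equation $f_0+f_5=0$, where $f_5(z,w)$ is a general homogeneous polynomial of degree $5$. By Bertini's theorem, $Y$ is smooth away from the origin $o$. Since $f_0$ is $3$-determined, the germ $(Y,o)$ is biholomorphic to $\{f_0=0\}$ at $0$. We fix such an identification.

\begin{lem}\label{lem:Y}
There is a closed $\GG_2$ structure $\varphi_Y$ on $\R\times(Y\setminus\{o\})$ which equals $\varphi_\cC$ on $\{0<r<r_0\}$, for some $r_0\in(0,1)$.
\end{lem}

\begin{proof}
The Fubini--Study form has the potential $\log(1+|z|^2+|w|^2)$ in the affine chart, and this vanishes only at $o$. In a fixed neighbourhood of $o$, take its regularized maximum with $c(1+r^2)$, where $c>0$ is small. After dividing by $c$, we obtain a K\"ahler form $\omega_Y$ on $Y\setminus\{o\}$ which equals $\omega_\cC$ near $o$.

By adjunction, $Y\setminus\{o\}$ has a nowhere vanishing holomorphic $3$-form $\Omega_Y$. Near $o$ it equals $F\Omega_\cC$, where $F$ and $1/F$ extend holomorphically over $o$ by normality. Normalize $F(o)=1$. Then $\RE(\Omega_Y-\Omega_\cC)$ is closed and $O(r^{6/5})$ as $r\to0$. Radial integration from the vertex gives a primitive $\beta_0=O(r^{11/5})$.

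Let $\zeta_0$ be a cut-off which equals $1$ for $r\le r_0$ and $0$ for $r\ge2r_0$, and put
\[
\varphi_Y=d\theta\wedge\omega_Y+\RE\Omega_Y-d(\zeta_0\beta_0).
\]
On $\{r\le2r_0\}$ this differs from $\varphi_\cC$ by at most $Cr_0^{6/5}$, so it is positive if $r_0$ is small.
\end{proof}

We define $N$ by gluing $\{r<r_0\}\subset X$ to $Y\setminus\{o\}$ along $\{0<r<r_0\}\subset\cC$. It is a compact $6$-manifold. We extend $r$ continuously to $N$ by the constant $r_0$.

\section{Liouville theorems}\label{sec:liouville}

\subsection{Harmonic $2$-forms on the cone}
The following gap underlies all of our linear estimates.

\begin{prop}\label{prop:gap}
On $2$-forms on $\R\times\cC$, every eigenvalue of $\cL+4$ is at least $(3/5)^2$.
\end{prop}

\begin{proof}
Suppose not. By \eqref{conelap} there is a nonzero complex harmonic $2$-form $\sigma$, homogeneous of rate $\mu=\nu-2$, with $\nu\in[0,\frac35)$ or $\nu$ purely imaginary. The real parts of $\mu$ and $\mu\pm1$ lie in $(-4,0)$. By Lemma \ref{lem:oneforms}, harmonic functions and $1$-forms of these three rates vanish. We use this repeatedly.

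The $d\theta$-component of $\sigma$ vanishes, so $\sigma$ is a form on $\cC$. Its trace vanishes. So do its $(2,0)$ and $(0,2)$ parts, which the parallel form $\Omega_\cC$ identifies with $1$-forms. Thus $\sigma$ is primitive of type $(1,1)$. Also $d^*\sigma=0$, whence $\pt^*\sigma=\bar\pt^*\sigma=0$.

Since $\nabla Z$ is the identity and $Z\lrcorner Rm=0$, the Weitzenb\"ock formula gives
\[
\Delta(Z\lrcorner\sigma)=Z\lrcorner\Delta\sigma+2d^*\sigma=0.
\]
Therefore $Z\lrcorner\sigma=0$, and by Cartan's formula
\begin{equation}\label{cartan}
Z\lrcorner d\sigma=\mathrm{Lie}_Z\sigma=\nu\sigma.
\end{equation}

By the K\"ahler identities, $\gamma=\pt\sigma$ is a primitive, coclosed $(2,1)$-form. The Hodge star acts on primitive $(2,1)$-forms as a scalar, so $d\gamma=0$. The $(2,0)$ part of \eqref{cartan} reads $Z^{0,1}\lrcorner\gamma=0$. Hence $\mathrm{Lie}_{Z^{0,1}}\gamma=0$, and
\[
\mathrm{Lie}_{JZ}\gamma=i\,\mathrm{Lie}_Z\gamma=i\nu\gamma.
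\]
The flow of $JZ$ has period $10\pi/3$, so either $\gamma=0$ or $\nu\in\frac35\mathbb Z$. The same argument applies to $\bar\pt\sigma$. If $\nu\neq0$ we conclude that $d\sigma=0$, and then $\sigma=0$ by \eqref{cartan}.

If $\nu=0$, then $Z\lrcorner\sigma=0$ and $\mathrm{Lie}_Z\sigma=0$, so $\sigma$ is pulled back from $L$. A pulled-back form is coclosed on $\cC$ exactly when it is coclosed on $L$. Since $d^*\sigma=0$ and $d^*d\sigma=0$, the form $\sigma$ is harmonic on $L$. It vanishes because $b_2(L)=0$.
\end{proof}

For the rest of this section we fix $\beta\in(\frac75,2)$.

\subsection{The heat equation on $X$}

\begin{lem}\label{lem:harm}
A harmonic $2$-form on $\R\times X$ which is $O(r^{-\beta})$ vanishes.
\end{lem}

\begin{proof}
A decaying harmonic $1$-form on $X$ vanishes, by the Bochner formula and the maximum principle. So our form $\sigma$ has no $d\theta$-component. By Proposition \ref{prop:gap}, no homogeneous harmonic $2$-form on the cone, with or without logarithmic factors, has a rate with real part in $(-\frac{13}5,-\frac75)$. The kernel of $\Delta$ in weighted spaces is constant on such an interval of weights \cite{LM}. Thus $\sigma=O(r^{-5/2})$, and integration by parts gives $d\sigma=0$ and $d^*\sigma=0$.

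Radial integration from infinity, together with $b_2(X)=b_1(L)=0$, gives $\sigma=d\xi$ on $X$ with $\xi=O(r^{-3/2})$. By \cite[Theorem 2.11]{CH} we can solve $\Delta f=d^*\xi$ with $f=O(r^{-1/2})$. Then $\xi-df$ is a decaying harmonic $1$-form. So $\xi=df$ and $\sigma=0$.
\end{proof}

\begin{lem}\label{lem:X}
Let $\sigma$ be a $2$-form on $\R\times X$ solving $\pt_t\sigma+\Delta\sigma=0$ for $t\in I$, with $|\nabla^j\sigma|\le C(1+r)^{-\beta-j}$ for $j\le2$. Suppose that either $I=(-\infty,0]$, or $I=[-a,0]$ and $\sigma(-a)=0$. Then $\sigma=0$.
\end{lem}

\begin{proof}
We have $|\pt_t\sigma|\le C(1+r)^{-\beta-2}$, and this function lies in $L^2(X)$. In the second case, integration in time gives $|\sigma|\le C(1+r)^{-\beta-2}$. We may then integrate by parts to see that $\|\sigma\|_{L^2}$ is nonincreasing, so $\sigma=0$.

In the first case put $u=\pt_t\sigma$. Interior estimates give $u=O(r^{-\beta-2})$, uniformly in time, and
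\[
\frac d{dt}\|u\|_{L^2}^2=-2\|du\|_{L^2}^2-2\|d^*u\|_{L^2}^2.
\]
As $\|u\|_{L^2}$ is bounded, the right side tends to $0$ along some sequence $t_k\to-\infty$. A subsequence of $u(t_k)$ converges locally smoothly, and in $L^2$ by dominated convergence. The limit is harmonic, so it is zero by Lemma \ref{lem:harm}. Monotonicity now gives $u=0$. Thus $\sigma$ is harmonic, and Lemma \ref{lem:harm} applies again.
\end{proof}

\subsection{The heat equation on the cone}
Let $e_i$ be an orthonormal basis of eigensections of $\cL$ on $2$-forms, extended homogeneously with rate $0$. Write the eigenvalues as $\nu_i^2-4$, so that $\nu_i\ge\frac35$ and $\nu_i\to\infty$. For $t<0$ and $j\ge0$ set
\[
G_{ij}=\pt_t^j\Big(r^{\nu_i-2}|t|^{-\nu_i-1}\exp\big(-r^2/4|t|\big)\Big)e_i,\qquad m_{ij}(\sigma,t)=\int_\cC\langle\sigma,G_{ij}(t)\rangle.
\]
By \eqref{conelap}, the substitution $\sigma=r^{\nu_i-2}h(r)e_i$ turns $-\Delta$ into $\pt_r^2+(2\nu_i+1)r^{-1}\pt_r$. Hence $\pt_tG_{ij}=\Delta G_{ij}$. Moreover,
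\begin{equation}\label{Gform}
G_{ij}=r^{\nu_i-2}|t|^{-\nu_i-1-j}P_{ij}(r^2/|t|)\exp\big(-r^2/4|t|\big)e_i,
\end{equation}
where $P_{ij}$ is a polynomial of degree exactly $j$.

\begin{lem}\label{lem:cone}
Let $\sigma$ be a $2$-form on $\R\times\cC$ solving $\pt_t\sigma+\Delta\sigma=0$ on an interval $I\subset(-\infty,0)$. Suppose that, for some $A\ge0$,
\[
|\nabla^k\sigma|\le C(r^2+|t|)^{A/2}r^{-\beta-k}\qquad\text{for }k\le2.
\]
Then each $m_{ij}=m_{ij}(\sigma(t),t)$ is independent of $t$, and the following hold.
\begin{enumerate}
\item[(a)] If $\sup I=0$ and $\nu_i+2j<A+2-\beta$, then $m_{ij}=0$.
\item[(b)] If $\inf I=-\infty$ and $\nu_i+2j>A+2-\beta$, then $m_{ij}=0$.
\item[(c)] If all the $m_{ij}$ vanish, then $\sigma=0$.
\end{enumerate}
In particular, if $A=0$ and either $\inf I=-\infty$ or $\sigma$ vanishes at one time, then $\sigma=0$.
\end{lem}

\begin{proof}
Differentiate $m_{ij}$ and integrate by parts. The boundary terms at infinity vanish because of the Gaussian factor. Those at the vertex are bounded by $Cr^{2-\beta+\nu_i}\to0$. So $m_{ij}$ is constant. By \eqref{Gform} and scaling,
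\[
|m_{ij}|\le C|t|^{(A+2-\beta-\nu_i-2j)/2},
\]
which gives (a) and (b).

In case (c), fix $t$ and let $\sigma_i(r)$ be the $e_i$-component of $\sigma$. By \eqref{Gform}, the function
\[
s\mapsto\int_0^\infty\sigma_i(r)\,r^{\nu_i+3}\exp(-sr^2)\,dr,
\]
which is holomorphic for $\RE s>0$, vanishes to infinite order at $s=1/4|t|$. Hence it vanishes identically, and $\sigma_i=0$ by uniqueness of Laplace transforms.

For the last assertion, note that $2-\beta<\frac35\le\nu_i$.
\end{proof}

\section{The approximate solution}\label{sec:approx}

Fix an integer $n\ge1$. We place the singular time at $t=0$ and work on $[-\delta,0)$, where $\delta\in(0,1)$ is small. Constants may depend on $n$, but never on $\delta$. The model will be inserted at the scale
\[
\lambda=\lambda(t)=|t|^{5n/6},\qquad\text{so that}\quad\lambda^{12/5}=|t|^{2n},\quad\lambda^{18/5}=|t|^{3n}.
\]

\subsection{Weights}
On $N\times[-\delta,0)$ define
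\begin{gather*}
R=\max\{r,\lambda\},\qquad\rho=\max\{R,|t|^{1/2}\},\qquad\ell=\min\{R,\delta^{1/2}\},\\
\ve=\rho^{2n}R^{-6/5},\qquad W_q=\ve^qR\rho^{-2}.
\end{gather*}
Explicitly,
\begin{equation}\label{weights}
\begin{aligned}
\ve&=(\lambda/R)^{6/5},&W_2&=\frac\lambda{|t|}(\lambda/R)^{7/5}&&\text{if }R\le|t|^{1/2},\\
\ve&=R^{2n-6/5},&W_2&=R^{4n-17/5}&&\text{if }R\ge|t|^{1/2}.
\end{aligned}
\end{equation}
Thus $(\lambda/R)^{6/5}\le\ve\le1$, and $W_q$ is nonincreasing in $q$. We have
\begin{equation}\label{W2}
W_2\le1+|t|^{\frac{5n}6-1},\qquad W_2\,\ell\le\delta^{1/2},\qquad W_2/\ell\le|t|^{-1}.
\end{equation}
The first two follow from \eqref{weights} and $\lambda^2/|t|\le\delta^{2/3}$. The third follows from $W_2\le R\rho^{-2}$ and $R/\ell\le\rho|t|^{-1/2}$.

For time-dependent tensors, we now write $\alpha=O(F)$ to mean
\[
|\nabla^i\pt_t^j\alpha|\le C_iFR^{-i-2j}\qquad\text{for all }i\ge0\text{ and }j=0,1.
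\]
We use the metric of $\varphi_\lambda$ on $\{r<r_0\}$ and that of $\varphi_Y$ on $\{r\ge\lambda\}$. On the overlap these give equivalent conditions.

\subsection{A polynomial solution on the cone}
By \eqref{scaledexp}, the leading part of $\sigma_\lambda-\sigma_\cC$ is
\[
H_0=|t|^{2n}\eta_2+|t|^{3n}\eta_3.
\]
The exponents are integers, and this allows us to complete $H_0$ to a solution of the linearized flow modulo gauge.

\begin{lem}\label{lem:poly}
On $\R\times\cC$ there are a $2$-form $H_1$, a vector field $V$ and a $1$-form $\xi$, all polynomial in $t$, such that
\begin{equation}\label{polyeq}
\pt_t(H_0+H_1)=\tau'(dH_1)+V\lrcorner\varphi_\cC+d\xi.
\end{equation}
On $\{\lambda\le r<r_0\}$ they satisfy
\[
H_1=O(W_2R^2),\qquad\xi=O(W_2R),\qquad V,\ \pt_tH_1=O(W_2).
\]
\end{lem}

\begin{proof}
For homogeneous $2$-forms of rate $\mu$, write $\alpha\equiv\alpha'$ if $\alpha-\alpha'=U\lrcorner\varphi_\cC+d\gamma$, with $U$ and $\gamma$ homogeneous of rates $\mu$ and $\mu+1$. Then \eqref{lin0} says that $\tau'(d\eta)\equiv-\Delta\eta$.

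Fix $p\in\{2,3\}$, and put $\mu=\mu_p\in\{-\frac75,-\frac{13}5\}$ and $k=pn$. As $\tau'(d\eta_p)=0$, we have $\Delta\eta_p=U'\lrcorner\varphi_\cC+d\gamma'$, with $U'$ and $\gamma'$ of rates $\mu-2$ and $\mu-1$. Both $\mu$ and $\mu+1$ lie in $(-4,0)$. So Lemma \ref{lem:oneforms} gives homogeneous solutions of $\Delta U=U'$ and $\Delta\gamma=\gamma'$. Then
\[
\hat\eta_p=\eta_p-U\lrcorner\varphi_\cC-d\gamma
\]
is harmonic, and $\hat\eta_p\equiv\eta_p$. By \eqref{conelap},
\[
\Delta(r^{2j+2}\hat\eta_p)=-(2j+2)(2j+2\mu+6)\,r^{2j}\hat\eta_p,
\]
and $2\mu+6>0$. Define $c_0=1$ and
\[
c_{j+1}=-\frac{(k-j)\,c_j}{(2j+2)(2j+2\mu+6)}.
\]
Put $\eta_{p,0}=\eta_p$, and $\eta_{p,j}=c_jr^{2j}\hat\eta_p$ for $1\le j\le k$. For $0\le j<k$ we then have
\[
-(k-j)\eta_{p,j}=\tau'(d\eta_{p,j+1})+V_{p,j}\lrcorner\varphi_\cC+d\xi_{p,j},
\]
where $V_{p,j}$ and $\xi_{p,j}$ have rates $\mu+2j$ and $\mu+2j+1$. Thus \eqref{polyeq} holds with
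\[
H_1=\sum_{p=2,3}\sum_{j=1}^{pn}|t|^{pn-j}\eta_{p,j},\qquad(V,\xi)=\sum_{p=2,3}\sum_{j=0}^{pn-1}|t|^{pn-1-j}(V_{p,j},\xi_{p,j}).
\]
The estimates follow from $|t|\le\rho^2$, $r\le\rho$ and $\rho^{2pn-2}R^{\mu_p}=W_p\le W_2$.
\end{proof}

\subsection{Gluing}
Let $\vartheta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $r_1<r_0/2$, and $\delta$ so small that $2\lambda<r_1$, put
\[
\zeta=\vartheta(r/\lambda)\big(1-\vartheta(r/r_1)\big)
\]
and
\[
\bar\sigma=\begin{cases}\sigma_\lambda+\zeta H_1&\text{on }\{r\le r_1\},\\ \sigma_\cC+\zeta(\sigma_\lambda-\sigma_\cC+H_1)&\text{on }\{r_1\le r<r_0\}.\end{cases}
\]
Define $\bphi(t)=d\bar\sigma$ on $\{r<r_0\}$, and $\bphi(t)=\varphi_Y$ elsewhere. This is a smooth family of closed $3$-forms on $\R\times N$.

\begin{prop}\label{prop:approx}
If $r_1$ and then $\delta$ are small enough, $\bphi(t)$ is a closed $\GG_2$ structure. There are a vector field $\bar V$ and a $2$-form $E$ such that
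\begin{equation}\label{approxeq}
\pt_t\bphi=d\big(\tau(\bphi)+\bar V\lrcorner\bphi-E\big),
\end{equation}
and, with $\bar T$ the torsion of $\bphi$,
\[
\bar T,\ \bar V=O(W_2),\qquad\pt_t\bphi=O(W_2/R),\qquad E=O(W_4).
\]
Moreover, $\bphi-\varphi_\lambda=O(W_2R)$ on $\{r\le r_1\}$, and $\bphi-\varphi_\cC=O(\ve^2)$ on $\{\lambda\le r<r_0\}$.
\end{prop}

\begin{proof}
The last two estimates follow from \eqref{scaledexp}, Lemma \ref{lem:poly} and $W_2R\le\ve^2$. The constants in them are independent of $r_1$. By \eqref{weights}, $W_2R\le\delta^{2/3}+r_1^{8/5}$ on $\{r\le r_1\}$, and $\ve^2\le(2r_1)^{8/5}$ on $\{r_1\le r\le2r_1\}$. So $\bphi$ is uniformly positive once $r_1$ and $\delta$ are small. We now fix $r_1$.

Since $\varphi_\lambda$ is torsion-free, $\bar T=O(W_2)$ on $\{r\le r_1\}$. On $\{r\ge r_1\}$ all quantities are $O(1)$, and $W_2$ and $W_4$ are bounded below, so all the required estimates hold there.

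Next, $\pt_t=-\frac{5n}6|t|^{-1}\lambda\pt_\lambda$ on functions of $\lambda$. So \eqref{scaledexp} and the remarks after it give
\begin{equation}\label{dtsigma}
\pt_t\sigma_\lambda=O(W_2),\qquad\pt_t(\sigma_\lambda-\sigma_\cC-H_0)=O(W_4),
\end{equation}
the second on $\{r\ge\lambda\}$. Here we used $|t|^{2n-j}\le\rho^{4n-2j}$ and $|t|^{4n-j}\le\rho^{8n-2j}$ for $j=1,2$. It follows that $\pt_t\bar\sigma=O(W_2)$ and $\pt_t\bphi=O(W_2/R)$.

Put $\bar V=\zeta V$ and
\[
E=\tau(\bphi)+\bar V\lrcorner\bphi+d(\zeta\xi)-\pt_t\bar\sigma,
\]
extending the last three terms by zero. Then \eqref{approxeq} holds and $E=O(W_2)$. This suffices on $\{r\le2\lambda\}$, where $\ve$ is bounded below. On $\{2\lambda\le r\le r_1\}$ we have $\zeta=1$, and \eqref{polyeq} gives
\[
E=\big[\tau(\varphi_\lambda+dH_1)-\tau'(dH_1)\big]+V\lrcorner(\bphi-\varphi_\cC)-\pt_t(\sigma_\lambda-\sigma_\cC-H_0).
\]
As $\tau(\varphi_\lambda)=0$, the bracket equals $\int_0^1(\tau'_s-\tau')(dH_1)\,ds$, where $\tau'_s$ is the linearization of $\tau$ at $\varphi_\lambda+s\,dH_1=\varphi_\cC+O(\ve^2)$. So the bracket is $O(\ve^2W_2)=O(W_4)$. The second term is also $O(\ve^2W_2)$, and the third is $O(W_4)$ by \eqref{dtsigma}.
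\end{proof}

In particular, the metric $\bar g(t)$ of $\bphi(t)$ has uniformly bounded geometry at the scale $R$ on $\R\times N$. Also $\ell^2|\pt_t\bar g|\le C\delta^{1/2}$, by \eqref{W2}.

\section{Linear estimates}\label{sec:linear}

Let $P=\pt_t+\Delta_{\bar g(t)}$, acting on $2$-forms. We construct a right inverse for $P$ on $[-\delta,t_1]$, with bounds independent of $\delta$ and of $t_1\in[-\delta/2,0)$.

\subsection{Function spaces}
For $q\in(\frac{11}3,4)$ put
\[
\beta=\tfrac65q-3\in(\tfrac75,\tfrac95),\qquad A=2nq-2,\qquad\text{so that}\quad W_q=\rho^AR^{-\beta-2}.
\]
The number $A+2-\beta$ is strictly increasing in $q$. We fix $q$ so that it avoids the discrete set $\{\nu_i+2j\}$, and define the finite set
\[
\cJ=\{(i,j):\nu_i+2j<A+2-\beta\}.
\]

Fix $\alpha\in(0,1)$ and a small $c>0$. For $k=0,2$, let $|u|_{k,\alpha}(x,t)$ be the scale-invariant parabolic $C^{k,\alpha}$ norm of $u$ on
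\[
B_{\bar g(t)}(x,c\ell)\times\big([t-c^2\ell^2,t]\cap[-\delta,t_1]\big),\qquad\ell=\ell(x,t).
\]
Thus $|u|_{2,\alpha}$ controls $|u|+\ell|\nabla u|+\ell^2|\nabla^2u|+\ell^2|\pt_tu|$. Since $\lambda(t-R^2)\le CR$, each of our weights varies by a bounded factor on such a cylinder. Let $\cX$ and $\cY$ be the Banach spaces of $2$-forms with norms
\[
\|\sigma\|_\cX=\sup\frac{|\sigma|_{2,\alpha}}{W_q\ell^2},\qquad\|f\|_\cY=\sup\frac{|f|_{0,\alpha}}{W_q}.
\]
As $\ell\le R$, we have
\begin{equation}\label{Xbound}
|\nabla^k\sigma|\le C\|\sigma\|_\cX\,\rho^AR^{-\beta-k}\qquad\text{for }k\le2.
\end{equation}

\subsection{Initial and terminal conditions}
The forms $G_{ij}(-1)$ are linearly independent. So there is a space $\mathcal U_1$ of smooth $2$-forms on $\R\times\cC$, compactly supported in $\cC$, which $(m_{ij}(\cdot,-1))_{(i,j)\in\cJ}$ maps isomorphically onto $\R^\cJ$. Let $\mathcal U_s=D_{\sqrt s}^*\,\mathcal U_1$. By scaling,
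\begin{equation}\label{iso}
(m_{ij}(\cdot,-s))_{(i,j)\in\cJ}:\mathcal U_s\to\R^\cJ\quad\text{is an isomorphism for all }s>0.
\end{equation}
The forms in $\mathcal U_\delta$ are supported where $r$ is comparable to $\delta^{1/2}$, so we may regard them as forms on $\R\times N$. We impose the conditions
\begin{equation}\label{bc}
\sigma(-\delta)\in\mathcal U_\delta,\qquad\int_{\{\lambda(t_1)<r<r_1\}}\langle\sigma(t_1),G_{ij}(t_1)\rangle=0\quad\text{for }(i,j)\in\cJ.
\end{equation}
The integrals are computed with the cone metric.

\begin{prop}\label{prop:linear}
There are $\delta_0>0$ and $C_1$ with the following property. If $\delta\le\delta_0$ and $t_1\in[-\delta/2,0)$, then for each $f\in\cY$ there is a unique $\sigma\in\cX$ satisfying $P\sigma=f$ and \eqref{bc}. It obeys $\|\sigma\|_\cX\le C_1\|f\|_\cY$.
\end{prop}

\begin{proof}
It suffices to prove the estimate. Indeed, the initial value problem is uniquely solvable on the compact manifold $S^1\times N$, and preserves invariance. The estimate shows that the linear map $\mathcal U_\delta\to\R^\cJ$, which sends initial data to the terminal integrals of the solution of $P\sigma=0$, is injective. It is therefore bijective, and this gives existence and uniqueness.

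All norms on $\mathcal U_1$ are equivalent. So the local Schauder estimates give, for $\sigma$ satisfying \eqref{bc},
\[
\|\sigma\|_\cX\le C\Big(\sup\frac{|\sigma|}{W_q\ell^2}+\|P\sigma\|_\cY\Big).
\]
If the estimate fails, there are therefore $\delta_k\to0$, terminal times $t_{1,k}$, forms $\sigma_k$ satisfying \eqref{bc}, and points $(x_k,t_k)$, such that
\[
\|\sigma_k\|_\cX\le C,\qquad\|P\sigma_k\|_\cY\to0,\qquad|\sigma_k|=W_q\ell^2\ \text{ at }(x_k,t_k).
\]
Let $R_k=R(x_k,t_k)$. After passing to a subsequence, we are in one of the three cases below.

In each case we rescale parabolically, including the $\theta$-direction, and normalize $\sigma_k$ to have norm $1$ at $(x_k,t_k)$. The Schauder bounds give a subsequential limit $\sigma$, which solves $\pt_t\sigma+\Delta\sigma=0$ on a static space. The convergence is locally uniform up to the ends of the time interval, so $\sigma\ne0$. We obtain a contradiction by showing that $\sigma=0$. In Cases 1 and 2 the limiting interval may be a single point; then $\sigma$ equals its initial data, which we shall see is zero.

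\smallskip
\emph{Case 1: $R_k\delta_k^{-1/2}\to\infty$.} Rescale lengths by $\delta_k^{-1/2}$ about $x_k$. The metrics converge to flat $\R^7$, and the normalized weight converges to $1$. The initial data vanish on any fixed rescaled ball for large $k$. So $\sigma$ is a bounded solution of the Euclidean heat equation with zero initial data, and $\sigma=0$.

\smallskip
\emph{Case 2: $R_k|t_k|^{-1/2}\to0$.} Rescale lengths by $R_k^{-1}$, move $t_k$ to $0$, and consider only earlier times. On bounded rescaled regions, $\rho/|t_k|^{1/2}\to1$ and $\lambda/\lambda(t_k)\to1$. The initial data vanish on such regions for large $k$, because $R_k\delta_k^{-1/2}\to0$. Hence $\sigma$ is either ancient or zero at its initial time.

Suppose $R_k/\lambda(t_k)$ is bounded. By Proposition \ref{prop:approx} the limit space is $\R\times X$, up to scale. By \eqref{Xbound}, $|\nabla^j\sigma|\le C(1+r)^{-\beta-j}$ for $j\le2$. Then $\sigma=0$ by Lemma \ref{lem:X}.

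Suppose instead that $R_k/\lambda(t_k)\to\infty$. Then $\ve\to0$ on compact subsets of the rescaled cone, so the limit space is $\R\times\cC$. Here $|\nabla^j\sigma|\le Cr^{-\beta-j}$ for $j\le2$. After a translation in time, Lemma \ref{lem:cone} with $A=0$ gives $\sigma=0$.

\smallskip
\emph{Case 3: $c|t_k|^{1/2}\le R_k\le C\delta_k^{1/2}$.} Rescale lengths by $R_k^{-1}$, without translating time. Since $R_k\to0$ and $5n/6>1/2$, we have $\lambda/R_k\to0$ on bounded rescaled time intervals. Also $\ve\to0$ on compact subsets of the rescaled cone. Thus $\sigma$ is defined on $\R\times\cC$, for times between $-s_0$ and $-s_1$, where
\[
s_0=\lim\delta_k/R_k^2\in(0,\infty],\qquad s_1=\lim|t_{1,k}|/R_k^2\in[0,\infty),\qquad s_1\le s_0/2.
\]
By \eqref{Xbound}, it satisfies the hypotheses of Lemma \ref{lem:cone}. If the rescaled times $t_k$ tend to $0$, the bound on $\pt_t\sigma_k$ shows that $\sigma$ is still nonzero at some negative time.

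We claim that $m_{ij}=0$ for $(i,j)\in\cJ$. If $s_1=0$, this is Lemma \ref{lem:cone}(a). If $s_1>0$, it follows from the terminal condition in \eqref{bc}, by \eqref{Xbound} and dominated convergence.

If $s_0=\infty$, the remaining $m_{ij}$ vanish by Lemma \ref{lem:cone}(b) and our choice of $q$. If $s_0<\infty$, then $\sigma(-s_0)\in\mathcal U_{s_0}$. The claim and \eqref{iso} force $\sigma(-s_0)=0$, so again all the $m_{ij}$ vanish. By Lemma \ref{lem:cone}(c), $\sigma=0$.
\end{proof}

\section{Finite-time singularities}\label{sec:sing}

We now prove Theorem \ref{thmB}. The operators $\cV$ and $\mathcal Q$ of Lemma \ref{lem:lin}, and all norms and covariant derivatives, are taken with respect to $\bphi(t)$ unless stated otherwise.

\subsection{Correcting the approximate solution}
Consider the equation
\begin{equation}\label{nonlinear}
P\sigma=E+\mathcal N(\sigma),\qquad\mathcal N(\sigma)=\mathcal Q(d\sigma)+\big(\bar V+\cV(d\sigma)\big)\lrcorner d\sigma.
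\end{equation}
Suppose that $\sigma$ is a smooth solution with $d\sigma$ small, and put
\[
\tilde\varphi=\bphi+d\sigma,\qquad U=\bar V+\cV(d\sigma).
\]
Apply $d$ to \eqref{nonlinear}, which removes the term $dd^*\sigma$, and add \eqref{approxeq}. By \eqref{lin} we obtain
\begin{equation}\label{gauged}
\pt_t\tilde\varphi=d\big(\tau(\tilde\varphi)+U\lrcorner\tilde\varphi\big)=\Delta_{\tilde\varphi}\tilde\varphi+\mathrm{Lie}_U\tilde\varphi.
\end{equation}

\begin{prop}\label{prop:solve}
For small $\delta$, equation \eqref{nonlinear} has a smooth solution on $(-\delta,0)$ such that
\begin{equation}\label{final}
|\nabla^j\sigma|\le C_jW_q\,\ell^{2-j}\qquad\text{for all }j\ge0\text{ and }t\in[-\delta/2,0).
\end{equation}
\end{prop}

\begin{proof}
We first work on $[-\delta,t_1]$. As $W_4\le W_q$, Proposition \ref{prop:approx} gives $\|E\|_\cY\le C_2$, with $C_2$ independent of $\delta$ and $t_1$. Let $\mathcal B$ be the closed ball of radius $2C_1C_2$ in $\cX$. For $\sigma\in\mathcal B$, the scale-invariant H\"older norms of $d\sigma$ and $\ell\nabla d\sigma$ are at most
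\[
CW_q\ell\le CW_2\ell\le C\delta^{1/2},
\]
by \eqref{W2}. The same bound $C\delta^{1/2}$ holds for $\ell\bar T$ and $\ell\bar V$.

Each term of $\mathcal N(\sigma)$ is the product of $\bar T$, $\bar V$ or $\nabla d\sigma$ with a smooth function of $d\sigma$ vanishing at $0$. Therefore $\mathcal N(0)=0$ and
\[
\|\mathcal N(\sigma)-\mathcal N(\sigma')\|_\cY\le C\delta^{1/2}\|\sigma-\sigma'\|_\cX\qquad\text{for }\sigma,\sigma'\in\mathcal B.
\]
Let $\mathcal G$ be the right inverse of $P$ given by Proposition \ref{prop:linear}. For small $\delta$, independently of $t_1$, the map $\sigma\mapsto\mathcal G(E+\mathcal N(\sigma))$ is a contraction of $\mathcal B$. Its fixed point solves \eqref{nonlinear}.

Now fix $\delta$ and let $t_1\nearrow0$. By the Arzel\`a--Ascoli theorem, a subsequence of the fixed points converges to a solution on $[-\delta,0)$ with $|\sigma|_{2,\alpha}\le CW_q\ell^2$.

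On each cylinder of size $\ell$, rescaled to unit size, \eqref{nonlinear} is a quasilinear system whose principal part is within $C\delta^{1/2}$ of that of $P$. The inhomogeneous term is $E=O(W_q)$. Differentiating the system and applying the interior Schauder estimates repeatedly, we obtain smoothness and \eqref{final}.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}
Let $\sigma$ be given by Proposition \ref{prop:solve}. The form $\tilde\varphi$ and the vector field $U$ descend to the compact manifold $M=S^1\times N$. Let $\Psi_t$ be the diffeomorphisms generated by $-U$, starting from the identity at $t=-\delta/2$. By \eqref{gauged},
\[
\varphi(t)=\Psi_t^*\tilde\varphi(t),\qquad t\in[-\delta/2,0),
\]
is a smooth solution of \eqref{flow}. The conclusions of the theorem are invariant under diffeomorphisms, so it is enough to estimate $\tilde\varphi$.

By \eqref{final} and Proposition \ref{prop:approx},
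\[
|\tilde\varphi-\bphi|\le CW_2\ell,\qquad|\nabla\tilde\varphi|\le CW_2,\qquad|\nabla^2\tilde\varphi|\le CW_2/\ell.
\]
Using \eqref{W2}, we deduce that the torsion $T$ of $\tilde\varphi$ satisfies
\[
|T|\le CW_2\le C\big(1+|t|^{\frac{5n}6-1}\big),\qquad|\Delta_{\tilde\varphi}\tilde\varphi|=2|dT|\le C\big(W_2/\ell+W_2^2\big)\le C|t|^{-1}.
\]
These are (b) and (c). In the same way, the curvature of $\tilde\varphi$ satisfies
\[
|Rm|\le C\big(R^{-2}+W_2/\ell\big)\le C\lambda^{-2}=C|t|^{-\frac{5n}3}.
\]

On $\{R\le|t|^{1/2}\}$ we have $\ell=R$, and
\[
R^j|\nabla^j(\tilde\varphi-\varphi_\lambda)|\le C_jW_2R\le C_j\lambda^2/|t|\to0.
\]
Since $|t|^{1/2}/\lambda\to\infty$, the forms $\lambda^{-3}(D_\lambda^{-1})^*\tilde\varphi(t)$ converge to $\varphi_X$ smoothly on compact subsets of $\R\times X$. The rescaled circles have length tending to infinity, so this is the asserted pointed convergence.

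Finally, $X$ is not flat, so $\sup_M|Rm|\ge c\lambda^{-2}$. This completes the proof of (a), and shows that the flow does not extend past $t=0$. Translating time by $T_0=\delta/2$ gives the theorem. \qed

\section{Concluding remarks}\label{sec:remarks}

The results above leave several questions open.
\begin{enumerate}
\item Our examples have a circle factor, and invariance along it is used throughout \S\ref{sec:linear}. Can a singularity with bounded torsion occur on a manifold with finite fundamental group?
\item The initial data were adjusted to remove finitely many unstable modes, and we make no claim of stability. Does bounded torsion imply extension for generic initial data?
\item For a singularity with bounded torsion, Chen \cite[Theorem 5.3]{Chen} showed that the curvature cannot be $o((T_0-t)^{-2})$. The slowest rate with bounded torsion given by Theorem \ref{thmB} is $(T_0-t)^{-10/3}$. What is the smallest possible exponent?
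\item What is the infimum of $\limsup_{t\nearrow T_0}(T_0-t)v(t)$ over all compact singular flows? By Theorems \ref{thmA} and \ref{thmB}, it is positive and finite.
\end{enumerate}

\end{document}
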